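\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}
\title{Undecidability of the Tiling Problem for Combinatorial Convex Monotiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convex polytope is a combinatorial prototile if Euclidean space has a locally finite face-to-face tiling by convex polytopes isomorphic to it. Determining these polytopes is the face-to-face form of a problem posed by Danzer in 1975. We prove that it is undecidable in $\E^3$ and in every higher dimension. We also show that the number of tiles that must meet at a vertex has no computable bound.
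\end{abstract}

\section{Introduction}\label{intro}

Wang's domino problem \cite{Wang} asks for an algorithm that tells whether given tiles can tile the plane. Berger \cite{Berger} showed that there is none. Undecidability has since been established under strong restrictions on the tiles, most recently for finite sets of convex tiles in the plane \cite{Convex} and for a single polycube in $\E^3$ \cite{DL}. In these results the tiles are rigid, and their shapes carry the computation. Here we take one convex tile and prescribe only its face lattice.

\subsection{Monotypic Tilings}

A \emph{copy} of a convex $d$-polytope $P$ is any convex polytope with the same face lattice. A tiling is \emph{face-to-face} if any two tiles meet in a common face, possibly empty. It is \emph{locally finite} if each bounded set meets finitely many tiles, and \emph{monotypic} if all tiles are copies of one polytope.

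\begin{definition}[Combinatorial Prototile]
A convex $d$-polytope $P$ is a \emph{combinatorial prototile} if $\E^d$ has a locally finite face-to-face tiling by copies of $P$. Otherwise $P$ is a \emph{nontile}.
\end{definition}

Every convex polygon is a combinatorial prototile. In 1975 Danzer asked whether every combinatorial type of convex $3$-polytope tiles space; see \cite{DGS}. The answer is yes if either of the two conditions on the tiling is dropped. Schulte \cite{S84a} proved this without the face-to-face condition, and Gr\"unbaum, Mani-Levitska and Shephard \cite{GMS} proved it without local finiteness.

\subsection{The Prototile Problem}

When both conditions are imposed, the answer depends on $P$. All simplicial $3$-polytopes are combinatorial prototiles \cite{GMS}. On the other hand, Schulte \cite{S84b,S85} found nontiles in every dimension $d\ge3$, among them the cuboctahedron and the icosidodecahedron. His work builds on the nonfacets of Perles and Shephard \cite{PS}. The problem of determining the combinatorial prototiles has remained open for every $d\geq3$; see the survey \cite{S11}. To our knowledge, its decidability had not been settled in any of these dimensions.

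\begin{theorem}\label{main}
Let $d\ge3$. From a Turing machine $M$ one can compute the face lattice of a convex $d$-polytope that is a combinatorial prototile if and only if $M$ halts on the empty tape. Hence no algorithm decides whether a convex $d$-polytope is a combinatorial prototile.
\end{theorem}

The guiding idea comes from Maiti's construction of hyperbolic convex monotiles with large Heesch number \cite{Maiti}. There the sizes of faces serve as labels, and many blocks, each imposing one local rule, are juxtaposed into a single vertex type. A parity obstruction forces the neighbours of certain faces, and the forcing passes from one corona to the next. We juxtapose blocks into a single polytope by connected sums. In \S\ref{tuples} the forcing takes place inside the spherical figure of one vertex, where successive rings must spell out the run of $M$. The sphere can close up only if the run ends. In \S\ref{tiles} we show that one closed sphere is enough to tile all of $\E^3$.

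Several other ingredients are classical. Obstructing a tiling by applying Euler's formula to a vertex figure is Schulte's method \cite{S85}, and we use it in the weighted form of Gersten's test \cite{Gersten}. Growing a tiling by attaching deformed copies of the tile goes back to \cite{GMS}. Connected sums of polytopes are treated in \cite{RG}, and encoding a machine row by row is due to Wang. The proofs rely on two quoted theorems: the undecidability of the halting problem, and Steinitz's theorem that every $3$-connected planar graph is the graph of a convex $3$-polytope \cite{Ziegler}.

\section{Preliminaries}\label{prelim}

Until \S\ref{higher}, polytopes are convex and $3$-dimensional. The \emph{size} of a $2$-face is its number of sides. Cyclic tuples are read up to rotation and reversal, and $k^{\times n}$ stands for $n$ consecutive entries $k$.

\begin{definition}[Type of a Vertex]
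The \emph{type} of a vertex of a polytope is the cyclic tuple of the sizes of the $2$-faces around it.
\end{definition}

\begin{definition}[Coloured Map]
A \emph{coloured map} is a finite decomposition of the sphere into \emph{nodes}, \emph{arcs} and polygonal \emph{regions}, in which every node has degree at least $3$ and every arc carries an integer, its \emph{colour}. The \emph{type} of a region is the cyclic tuple of the colours of its sides. A \emph{coloured polytope} is a polytope with coloured edges.
\end{definition}

Consider a vertex of a locally finite face-to-face tiling of $\E^3$ by copies of $P$. The tiles cut a small sphere around it into convex spherical polygons. All their angles are less than $\pi$, so every node has degree at least $3$. Colour each arc by the size of the $2$-face that contains it. We obtain a coloured map, the \emph{figure} of the vertex, and the types of its regions are vertex types of $P$.

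\begin{definition}[Block]
A \emph{block} of type $\mathfrak{k}$ is a polytope with two distinguished vertices, the \emph{root} and the \emph{apex}, of the following form. The root has type $\mathfrak{k}$, and the $2$-faces containing it are called \emph{walls}. The other $2$-faces are the \emph{apex triangles}, which join the apex to those edges of the walls that miss the root.
\end{definition}

The face lattice of a block is determined by its type.

\begin{definition}[Patch]
Let $\K$ be a finite face-to-face family of polytopes, called \emph{cells}, with union $|\K|$. A \emph{boundary face} is a $2$-face lying in only one cell. It is \emph{outward} if the origin $O$ lies strictly on the same side of its plane as that cell. We call $\K$ a \emph{patch} if $O$ is interior to $|\K|$ and all boundary faces are outward.
\end{definition}

\subsection{Extension Mechanisms}

The first lemma is the standard connected sum, with control over the position of the new vertices.

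\begin{lemma}\label{sum}
Let $\sigma$ and $\tau$ be triangular faces of polytopes $C$ and $R$, with a given bijection between their vertices. Let $q$ be a point beyond $\sigma$ and beneath all other $2$-faces of $C$. Then $R$ has a projective image in which $\tau$ coincides with $\sigma$ as prescribed, while the other vertices are interior to $\conv(\sigma,q)$ and arbitrarily close to $q$. The union of this image with $C$ is a polytope $C\#R$, whose proper faces are those of the two summands other than $\sigma$.
\end{lemma}

\begin{proof}
Extend the barycentric coordinates of $\tau$ to affine functions $\lambda_1,\lambda_2,\lambda_3$. Let $\delta$ be an affine function that vanishes on $\tau$ and is positive on $R\setminus\tau$. Send $x$ to the point whose barycentric coordinates in $\conv(\sigma,q)$ are proportional to
\[
(\lambda_1+N\delta,\ \lambda_2+N\delta,\ \lambda_3+N\delta,\ N^2\delta)(x).
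\]
For large $N$ this is a projective map defined on all of $R$. The vertices outside $\tau$ go to interior points that tend to $q$ as $N\to\infty$. By the choice of $q$, the dihedral angles of the union along the sides of $\sigma$ are less than $\pi$. So the union is convex, and no faces merge.
\end{proof}

The second lemma completes an arbitrary ring of walls to a block. Let $W$ be a pointed $3$-dimensional polyhedral cone with vertex $0$. Suppose that each side of $W$ is spanned by a convex polygon with a vertex at $0$, and that consecutive polygons share an edge. Let $x_1,\dots,x_m$ be their nonzero vertices in cyclic order, and let $a$ be interior to $W$. For $\mu\in\mathbb{R}$, let $\gamma$ be the function on $W$ that is linear on each cone spanned by $a,x_i,x_{i+1}$, with $\gamma(x_i)=1$ and $\gamma(a)=\mu$.

\begin{lemma}\label{block}
Let $\mu$ be sufficiently negative, and let $\ell$ be any linear function such that $\gamma+\ell>0$ on $W\setminus\{0\}$. Then $\{x\in W:\gamma(x)+\ell(x)\le1\}$ is a block with root $0$. Its walls are the images of the given polygons under $x\mapsto x/(1+\ell(x))$.
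\end{lemma}

\begin{proof}
The points $x_{i-1}$ and $x_{i+1}$ lie on opposite sides of the plane spanned by $a$ and $x_i$. Hence
\[
x_{i-1}+\lambda x_{i+1}=\kappa x_i+\nu a\qquad\text{with }\lambda>0.
\]
The function $\gamma$ bends strictly convexly across this plane exactly when $1+\lambda>\kappa+\nu\mu$. If $x_i$ is not on an edge of $W$, then $\nu=0$, and the inequality says that the polygon containing $x_i$ is strictly convex there. If $x_i$ is on an edge of $W$, then $\nu>0$, because $a$ lies inside the dihedral angle at that edge. The inequality then holds for all sufficiently negative $\mu$.

Thus $\gamma+\ell$ is convex, and its maximal domains of linearity are the $m$ given cones. Each of them contributes one apex triangle, and each side of $W$ contributes one wall.
\end{proof}

A suitable $\ell$ always exists, since $W$ is pointed. In particular, there are blocks of every type with at least three entries, all at least $3$.

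\begin{lemma}\label{patch}
Let $\K$ be a patch.
\begin{enumerate}[label=(\alph*)]
\item Every ray from $O$ meets the boundary of $|\K|$ in exactly one point.
\item Let $\sigma$ be a triangular boundary face of a cell $C$, and let $w$ be a vertex of $\sigma$. Any connected sum $C\#R$ along $\sigma$ can be realized so that replacing $C$ by $C\#R$ gives a patch. The new vertices can be taken in the cone from $O$ over $\sigma$ and arbitrarily close to $w$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (a)]
A ray that avoids all edges can cross a boundary face only from the inside to the outside. Taking limits, we see that $|\K|$ is star-shaped about $O$. Suppose that $x$ and $\lambda x$ are boundary points, with $0<\lambda<1$. Exterior points accumulate at $\lambda x$, and the rays beyond them remain exterior. So the whole segment from $\lambda x$ to $x$ lies in the boundary. This is impossible, since the plane of a boundary face never contains $O$.
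\end{proof}

\begin{proof}[Proof of (b)]
Apply Lemma~\ref{sum} with $q=(1+\varepsilon)y$, where $y$ is a relatively interior point of $\sigma$ close to $w$ and $\varepsilon>0$ is small. By (a), the image of $R$ meets $|\K|$ only in $\sigma$, so the family remains face-to-face. Let $x$ be relatively interior to a $2$-face $F\neq\sigma$ of this image. The segment from $O$ to $x$ passes through the relative interior of $\sigma$, which lies strictly on the inner side of the plane of $F$. Hence so does $O$, and $F$ is outward.
\end{proof}

\section{Cyclic Tuples That Simulate a Turing Machine}\label{tuples}

Fix a Turing machine $M$ with one two-way tape, started on the empty tape at square $0$. Once $M$ halts, its configuration stays fixed.

\subsection{Construction of the Tuples}

\textbf{The run.} The \emph{content} of a square is its tape letter, together with the state of $M$ if the head is there. For integers $i,j\ge0$, define a \emph{symbol} $c(i,j)$ as follows. If $i+j=2t$, it is the content of square $(i-j)/2$ at time $t$. If $i+j=2t+1$, it is the ordered pair of the contents of squares $(i-j-1)/2$ and $(i-j+1)/2$ at time $t$.

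The symbols belong to a finite alphabet. At time $t$ the squares outside $[-t,t]$ are empty. Hence there is a function $F$, computable from $M$, such that
\begin{equation}\label{rule}
c(i,j)=F\big(c(i-1,j),\,c(i,j-1)\big)\qquad\text{for }(i,j)\ne(0,0),
\end{equation}
where an argument with a negative coordinate is replaced by a dummy letter. Call a symbol \emph{running} if it contains the head in a non-halting state. Then $M$ halts if and only if some row $i+j=n$ contains no running symbol.

\medskip
\textbf{The cone.} Triangulate the quadrant $i,j\geq0$ by joining lattice points that differ by $\pm e_1$, $\pm e_2$ or $\pm(e_1-e_2)$. Take five such \emph{sectors}, indexed by $k\in\mathbb{Z}/5$, and identify $(0,j)$ in sector $k$ with $(j,0)$ in sector $k+1$. The result is a triangulated plane $\Lambda$, whose vertices we call \emph{sites}. The \emph{pole} $(0,0)$ has five neighbours, and every other site has six. The site $(i,j)$ belongs to \emph{ring} $i+j$. Every triangle lies in exactly one sector.

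Put $\bar 0=0$, and for $i>0$ let $\bar\imath\in\{1,2,3\}$ be congruent to $i$ modulo $3$. A \emph{live state at a site $x$} consists of a bit, $0$ or $1$, and one record $(k,\bar\imath,\bar\jmath,\text{symbol})$ for each sector $k$ containing $x$. Here $(i,j)$ are the coordinates of $x$ in sector $k$, and the symbol is any element of the alphabet. There are finitely many live states. We add one more state, called \emph{blank}.

\begin{definition}[Star]
A \emph{star} is a state, its \emph{centre}, surrounded by a cycle of states. It must be of one of two kinds. Either the centre is blank and is surrounded by six arbitrary states, or the star is obtained as follows. Give a site $x$ a live state at $x$, and give each neighbour $y$ either the blank state or a live state at $y$, subject to these rules.
\begin{enumerate}[label=(\roman*)]
\item The neighbours in the previous ring and in the same ring are live. Those in the same ring have the same bit as $x$.
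\item In each sector containing $x$, the symbol of $x$ is $c(0,0)$ if $x$ is the pole. Otherwise it is obtained by \eqref{rule} from the symbols of $x-e_1$ and $x-e_2$.
\item If $x$ has bit $0$, its neighbours in the next ring are live. If $x$ has bit $1$, they are blank, and no symbol of $x$ is running.
\end{enumerate}
\end{definition}

All stars with a live centre already arise at sites with coordinates at most $4$, so the stars can be listed. The six difference vectors are distinct and nonzero modulo $3$. This gives the following property.
\begin{itemize}
\item[(D)] In a star with live centre $s$, the direction of a live neighbour $s'$ is determined by $s$ and $s'$. In particular, the live neighbours differ from one another and from $s$.
\end{itemize}
Here the \emph{direction} of a neighbour $y$ of $x$ is the vector $y-x$ in each sector containing both. The cycle of five or six directions depends only on $s$.

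\medskip
\textbf{The tuples.} Give each unordered pair $\{s,s'\}$ of states, with $s=s'$ allowed, its own integer $\langle s,s'\rangle\ge6$. Write $\beta$ for the integer given to the pair of two blank states. Let $K$ consist of these integers together with $3$ and $5$. The finite list $\G$ consists of the following cyclic tuples:
\begin{enumerate}
\item the \emph{star tuples} $[\langle s,s_1\rangle,\dots,\langle s,s_n\rangle]$, one for each star with centre $s$ and cycle $s_1,\dots,s_n$;
\item the tuple $[\beta^{\times7}]$;
\item the \emph{caps} $[k,\beta^{\times7}]$, for $k\in K$.
\end{enumerate}
A cyclic tuple is \emph{inert} if it has at least four consecutive pairs of entries equal to $\{3,5\}$. No tuple of $\G$ is inert. Inert tuples will be the types of those vertices of our polytope that play no part in the computation.

\subsection{Closing the Sphere}

\begin{proposition}\label{halts}
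Suppose that $M$ halts. Then every convex polygon with sides coloured from $K$ is a face of a coloured polytope whose other $2$-faces have types in $\G$.
\end{proposition}

\begin{proof}
Choose $T$ such that row $T$ has no running symbol. Subdivide each face of the icosahedron into $N^2$ triangles in the regular way, with $N$ much larger than $T$. Near each of its twelve vertices of degree $5$, this triangulation is a copy of $\Lambda$. Give the sites in rings $0,\dots,T$ of these copies the live states with symbols $c(i,j)$, with bit $1$ on ring $T$ and bit $0$ before it. Make all other vertices blank. Each vertex then forms a star with its neighbours.

The dual map is a polytope by Steinitz's theorem; it is one of Goldberg's polyhedra \cite{Goldberg}. Colour the edge between faces in states $s$ and $s'$ by $\langle s,s'\rangle$. Every $2$-face then has a star tuple as its type. Truncate a vertex lying in three faces of type $[\beta^{\times6}]$, and colour the new edges $\beta$. This gives a coloured polytope $Q_*$ with one triangle of type $[\beta,\beta,\beta]$ and all other types in $\G$.

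For $k\in K$, take a pyramid over an octagon of type $[k,\beta^{\times7}]$ and colour its lateral edges $\beta$. Use Lemma~\ref{sum} to glue a copy of $Q_*$ onto each of the seven lateral triangles over the sides listed as $\beta$. The resulting coloured polytope $Q_k$ has one triangle of type $[k,\beta,\beta]$ and all other types in $\G$.

Finally, take a pyramid over the given polygon, with lateral edges coloured $\beta$. Onto the triangle over each side of colour $k$, glue a copy of $Q_k$ with matching colours.
\end{proof}

\subsection{Propagation of the Obstruction}

\begin{proposition}\label{runs}
Suppose that $M$ does not halt. Then there is no coloured map in which the type of every region is inert or belongs to $\G$.
\end{proposition}

We assume that such a map exists and derive a contradiction. For each region whose type is a star tuple, fix a star that produces it, and call the region a \emph{star region}. It is \emph{active} if its centre is live with bit $0$, and then its corners are also called active. All neighbours in the star of an active region are live, and each active corner belongs to exactly one sector.

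A \emph{seed} is a star region whose centre is a live state at the pole. Seeds are active, since $c(0,0)$ is running. A node is \emph{regular} if it has degree $3$ and lies in three star regions.

Two mirror images of a region always match along a side. The next lemma uses parity to exclude this at regular nodes.

\begin{lemma}\label{parity}
Let an active corner of a region with centre $s$ lie at a regular node, between sides coloured $\langle s,s'\rangle$ and $\langle s,s''\rangle$. Then the regions across these sides have centres $s'$ and $s''$, and the third arc at the node has colour $\langle s',s''\rangle$.
\end{lemma}

\begin{proof}
The centre of a star region belongs to the pair of states on each of its sides. So the two other centres are $p\in\{s,s'\}$ and $q\in\{s,s''\}$, and the pair on the third arc contains both $p$ and $q$.

If $p=s'$ and $q=s$, the third arc has colour $\langle s,s'\rangle$. The region with centre $s'$ then has two neighbours $s$ in its star, contrary to (D). The case $p=s$, $q=s''$ is symmetric. If $p=q=s$, then by (D) the three arcs determine three directions at $s$, any two of which are consecutive. A cycle of length $5$ or $6$ contains no triangle, so this is also impossible. Hence $p=s'$ and $q=s''$.
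\end{proof}

\begin{lemma}\label{defects}
If the map has $p$ seeds, then at least $5p$ active corners lie at nodes that are not regular.
\end{lemma}

\begin{proof}
Fix a seed and a sector $k$. Row by row, we try to assign an active region $f(x)$ to each site $x=(i,j)$ of this sector, starting with the seed as $f(0,0)$. We require two things.
\begin{itemize}
\item The centre of $f(x)$ has the record $(k,\bar\imath,\bar\jmath,c(i,j))$.
\item For adjacent assigned sites $x$ and $y$, the side of $f(x)$ in direction $y-x$ is the side of $f(y)$ in direction $x-y$.
\end{itemize}

Suppose that rows $0,\dots,n$ are assigned, and that all corners in sector $k$ of the regions of row $n$ lie at regular nodes. For $x$ in row $n$, let $f_1(x)$ and $f_2(x)$ be the regions across the sides of $f(x)$ in directions $e_1$ and $e_2$. Apply Lemma~\ref{parity} at the corner between these sides. It shows that $f_1(x)$ and $f_2(x)$ are star regions whose centres are the live states listed in the star of $f(x)$. By (D), they are adjacent to $f(x)$ and to each other in the required directions.

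Suppose that $x'=x+e_1-e_2$ also lies in the sector. Apply Lemma~\ref{parity} at the corner of $f(x)$ between directions $e_1-e_2$ and $e_1$. The third arc there separates $f(x')$ from $f_1(x)$, and by (D) it is the side of $f(x')$ in direction $e_2$. Thus $f_1(x)=f_2(x')$, and we may define row $n+1$ by $f(x+e_1)=f_1(x)$ and $f(x+e_2)=f_2(x)$.

By rule (ii), the new regions carry the symbols $c(i,j)$. By rule (i), they all have the same bit. Since $M$ does not halt, one of their symbols is running, so this bit is $0$ by rule (iii). Row $n+1$ is therefore active and satisfies both requirements.

The construction can be retraced. From a region with a record $(k,\bar\imath,\bar\jmath,\cdot)$, cross the side in direction $-e_1$ if $\bar\imath\neq0$. Cross the side in direction $-e_2$ if $\bar\imath=0\ne\bar\jmath$, and stop otherwise. Starting from $f(i,j)$, this walk stops at the seed after exactly $i+j$ steps. So an assigned region, together with $k$, determines both its seed and its row.

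The map is finite, so the construction fails at some row. Some assigned region therefore has a corner in sector $k$ at a node that is not regular. This corner determines $k$, and hence the seed. Different choices of the seed and the sector thus give different corners.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{runs}]
Give every corner an angle.
\begin{itemize}
\item In star regions and in regions of type $[\beta^{\times7}]$, all angles are $2\pi/3$.
\item In a cap $[k,\beta^{\times7}]$, the two angles on the side listed as $k$ are $\pi$, and the other six are $2\pi/3$.
\item In an inert region, the angle is $\pi/2$ between sides coloured $3$ and $5$, and $\pi$ elsewhere.
\end{itemize}
The \emph{curvature} of a region is $2\pi-\sum(\pi-\theta)$, summed over its angles $\theta$. The curvature of a node is $2\pi$ minus the sum of the angles there. By Euler's formula, the curvatures of all regions and nodes add up to $4\pi$.

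A seed has curvature $\pi/3$. Every other region has curvature at most $0$; for an inert region this follows from its four right angles.

Every node has curvature at most $0$. This is clear if its degree is at least $4$, or if it has no right angle. Otherwise its three arcs have colours $3$, $5$ and some $k$. If $k\in\{3,5\}$, the angles are $\pi/2$, $\pi/2$ and $\pi$. If not, they are $\pi/2$, $\pi$ and $\pi$.

Now consider a node that is not regular and has $m\ge1$ active corners. We claim that its curvature is at most $-m\pi/6$. If its degree is at least $4$, this holds because every angle is at least $\pi/2$ and active angles equal $\pi/2+\pi/6$. If its degree is $3$, one of its regions is not a star region, so $m\le2$. Each of the three corners has a side whose colour comes from two live states. Hence the corner of that region has angle $\pi$, and the other two have angle at least $2\pi/3$. The curvature is at most $-\pi/3$, which proves the claim.

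With $p$ seeds, Lemma~\ref{defects} now gives
\[
4\pi\le \frac{p\pi}{3}-\frac{5p\pi}{6}\le0,
\]
a contradiction.
\end{proof}

\section{Polytopes That Tile Exactly When the Machine Halts}\label{tiles}

\subsection{Construction of the Prototile}

Let $B_1,\dots,B_r$ be blocks whose types are the tuples of $\G$. Take a simplicial polytope $S$ with $r$ pairwise disjoint triangles, for instance a finely subdivided icosahedron. Glue each $B_j$ along one of its apex triangles onto the $j$-th of these triangles. In the resulting polytope $P_0$, every $2$-face other than a wall is a triangle; call these triangles \emph{plain}. Glue an icosidodecahedron, along one of its triangles, onto every plain triangle. Call the result $P$. It is a polytope by Lemma~\ref{sum}, and its face lattice is computable from $M$.

\begin{lemma}\label{types}
The polytope $P$ has the following properties.
\begin{enumerate}[label=(\alph*)]
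\item The size of every $2$-face lies in $K$. In particular, $P$ has no quadrilateral faces.
\item Every vertex type of $P$ is inert or belongs to $\G$.
\item Every block with type in $\G$ becomes a copy of $P$ when suitable polytopes are glued onto its apex triangles.
\end{enumerate}
\end{lemma}

\begin{proof}
The $2$-faces of $P$ are walls, triangles and pentagons, which gives (a).

No gluing touches a root, so the roots keep their types. The vertices of $P$ outside $P_0$ have type $[3,5,3,5]$, which is inert. Every vertex of $P_0$ other than a root lies in at least two plain triangles. Indeed, a vertex of $S$ lies in at least three triangles of $S$, of which at most one was used. Any other such vertex lies in at least two apex triangles of its block, none of which was used. At that vertex, each plain triangle is replaced by three consecutive faces of sizes $5,3,5$. The type becomes inert, which gives (b).

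For (c), identify the block with some $B_j$. Onto the triangle used for the connection with $S$, glue the connected sum of all the summands of $P$ on the other side of that triangle. Onto the remaining apex triangles, glue icosidodecahedra.
\end{proof}

\subsection{Proof of Theorem~\ref{main} in Dimension Three}

For $\eta>0$, call a patch \emph{$\eta$-narrow} if each boundary face lies in a cone $\{x:\langle n,x\rangle>\eta|x|\}$ for some unit vector $n$. These cones are open and convex. The main step covers one boundary vertex while creating new vertices only far away.

\begin{lemma}\label{bury}
Suppose that $M$ halts. Let $\K$ be an $\eta$-narrow patch of copies of $P$, let $v$ be a boundary vertex, and let $\rho>0$. Then finitely many copies of $P$ can be added to give an $\eta$-narrow patch in which $v$ is interior and every new vertex has distance greater than $\rho$ from $O$.
\end{lemma}

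\begin{proof}
Let $\Phi_1,\dots,\Phi_n$ be the boundary faces at $v$, in cyclic order. Use Cartesian coordinates $(\xi,\zeta)\in\mathbb{R}^2\times\mathbb{R}$ centred at $v$, with $O$ on the negative $\zeta$-axis. Put $A_t(\xi,\zeta)=(\xi,t\zeta)$. A $2$-face of a polytope is \emph{upper} if its outer normal has positive $\zeta$-coordinate.

Each $\Phi_i$ is outward, so it is an upper face of its cell. By Lemma~\ref{patch}(a), the flattened polygons $A_0\Phi_i$ surround $v$ exactly once in the plane $\zeta=0$, each with an angle less than $\pi$ at $v$.

\medskip
\textbf{Step 1: blocks over the flattened faces.} The unit vectors along the $n$ flattened edges at $v$ are the vertices of a convex polygon $f_0$ with $v$ in its interior. Colour its $i$-th side by the size of $\Phi_i$. By Lemma~\ref{types}(a) and Proposition~\ref{halts}, $f_0$ is a face of a coloured polytope $Q$ in the half-space $\zeta\geq0$ whose other $2$-faces have types in $\G$. For each $2$-face $f\neq f_0$, let $W_f$ be the cone from $v$ over $f$. These pointed cones form a fan that covers the half-space.

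For a vertex $u$ of $f_0$, let $V_u$ be the far end of the flattened edge at $v$ in direction $u$. For the other vertices of $Q$, put $V_u=u$. In the cone over each edge $uu'$ of $Q$, place a convex polygon with edges $vV_u$ and $vV_{u'}$, whose size is the colour of $uu'$. For the sides of $f_0$, use the polygons $A_0\Phi_i$.

Lemma~\ref{block} gives a function $\gamma_f$ on each $W_f$, and these functions agree on common sides. Every generator used in that lemma is either a vertex of some $A_0\Phi_i$, where $\gamma_f=1$, or has $\zeta>0$. Hence, for large $N$, every $\gamma_f+N\zeta$ is positive on $W_f\setminus\{v\}$ and has a positive $\zeta$-coefficient on each domain of linearity. So the sets
\[
E_f=\{x\in W_f:\gamma_f(x)+N\zeta(x)\le1\}
\]
are blocks with root $v$ and types in $\G$, and their apex triangles are upper.

These blocks meet face-to-face. The polygons $A_0\Phi_i$ are among their walls, and every other wall is shared by two blocks. The block $E_f$ meets the plane $\zeta=0$ in $\{v\}$, an edge at $v$, or one $A_0\Phi_i$, according as $f\cap f_0$ is empty, a vertex or an edge. All vertices outside the $A_0\Phi_i$ have $\zeta>0$; call them \emph{new}.

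\medskip
\textbf{Step 2: undoing the flattening.} For small $t>0$, move each vertex $A_0x$ of a flattened face to $A_tx$. Keep the apexes and the new neighbours of $v$ fixed. Every other new vertex lies in a unique wall and is a linear combination of the two neighbours of $v$ in that wall; keep its coefficients fixed. The vertices move continuously and all walls remain planar. For small $t$, the convex hulls $E_f(t)$ are therefore blocks of the same types, with upper apex triangles.

Consider the cones from $v$ over all apex triangles. Add the cones spanned by the negative $\zeta$-axis and the edges of the $A_t\Phi_i$ that miss $v$. At $t=0$ these form a complete simplicial fan. They still do for small $t$, because the determinants of the cones keep their signs and the induced map of spheres keeps degree one. Each block is the union of the tetrahedra joining $v$ to its apex triangles. So the blocks $E_f(t)$ meet one another, and meet the polygons $A_t\Phi_i$, in the same pattern as at $t=0$. They do not meet the negative $\zeta$-axis.

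Now put $D_f=A_t^{-1}E_f(t)$. These blocks rest on the actual faces $\Phi_i$, and their apex triangles are upper. As $t\to0$, their new vertices have bounded $\xi$-coordinates and $\zeta\to\infty$. Their distances from $O$ thus tend to infinity, and their directions from $O$ tend to that of $v$.

Fix $t$ so small that all new vertices are farther than $\rho$ from $O$ and lie in each of the $n$ open cones that witness the narrowness of $\Phi_1,\dots,\Phi_n$. The old vertices of any one block lie in a single $\Phi_i$. Hence every apex triangle lies in one of these cones.

\medskip
\textbf{Step 3: the enlarged family is a patch.} Let $U$ be the union of the blocks $D_f$. Its boundary consists of the $\Phi_i$ and the apex triangles, and $O\notin U$. An apex triangle is upper, so $v$ lies strictly below its plane. The point $O$ lies directly below $v$, so the triangle is outward.

It follows that a generic ray from $O$ can enter $U$ only through some $\Phi_i$. Taking limits, every point of $U$ lies on a ray from $O$ at or beyond a point of some $\Phi_i$. Lemma~\ref{patch}(a) gives
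\[
U\cap|\K|=\Phi_1\cup\dots\cup\Phi_n .
\]
Each $D_f$ meets this set in a single face, which is also a face of a cell of $\K$. So the enlarged family is face-to-face. Its boundary faces are old boundary faces and apex triangles. It is therefore an $\eta$-narrow patch, and $v$ is interior to it.

\medskip
\textbf{Step 4: completing the blocks.} By Lemma~\ref{types}(c), each $D_f$ becomes a copy of $P$ after connected sums along its apex triangles. Perform these one at a time using Lemma~\ref{patch}(b), with $w$ the apex. The vertices added are close to the apex, so they are farther than $\rho$ from $O$. The faces added lie in the cone from $O$ over the triangle they replace, so the patch remains $\eta$-narrow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $d=3$]
Suppose that $P$ is a combinatorial prototile. By Lemma~\ref{types}(b), the figure of a vertex of a tiling is a coloured map all of whose types are inert or in $\G$. By Proposition~\ref{runs}, $M$ halts.

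Conversely, suppose that $M$ halts. A single copy of $P$ with $O$ in its interior is an $\eta$-narrow patch for some $\eta>0$. For $\rho=1,2,3,\dots$ in turn, apply Lemma~\ref{bury} as long as some boundary vertex is within distance $\rho$ of $O$. Each application reduces the number of such vertices, so each round is finite.

After round $\rho$, every boundary face has a unit vector $n$ with $\langle n,x\rangle>\eta\rho$ at all its vertices, and hence on the whole face. The closed ball of radius $\eta\rho$ about $O$ is then interior to the patch, and it meets no tile added later. The union of all the patches is therefore a locally finite face-to-face tiling of $\E^3$ by copies of $P$.
\end{proof}

\subsection{Passage to Higher Dimensions}\label{higher}

\begin{proof}[Proof of Theorem~\ref{main} for $d>3$]
Let $m=d-3$ and $I=[0,1]$, and take the polytope $P\times I^m$. If $M$ halts, the product of a tiling of $\E^3$ by copies of $P$ with the cubical tiling of $\E^m$ is a tiling of the required kind.

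Conversely, suppose that $P\times I^m$ is a combinatorial prototile, and identify the face lattice of each tile with that of $P\times I^m$. Let $G$ be a face of the form $\{v\}\times I^m$ in some tile. The facets of this tile that contain $G$ have the form $\Phi\times I^m$, where $\Phi$ is a $2$-face of $P$ at $v$.

By Lemma~\ref{types}(a), $\Phi$ is not a quadrilateral. The non-quadrilateral $2$-faces of $\Phi\times I^m$ are thus the pairwise disjoint faces $\Phi\times\{\text{vertex}\}$. In $P\times I^{m-1}$, by contrast, some distinct non-quadrilateral $2$-faces intersect. So in the neighbouring tile the same facet has the form $\Phi'\times I^m$, with $\Phi'$ of the same size as $\Phi$. Moreover, the faces $\{\text{vertex}\}\times I^m$ of this facet are exactly its $m$-faces that share no edge with a non-quadrilateral $2$-face. Hence $G$ has the form $\{v'\}\times I^m$ in the neighbouring tile too.

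The tiles containing $G$ are connected to one another across facets containing $G$, so this holds in all of them. They cut a small $2$-sphere normal to $G$ into convex spherical polygons. Colour the arc lying in a facet $\Phi\times I^m$ by the size of $\Phi$. We obtain a coloured map whose types are vertex types of $P$. By Lemma~\ref{types}(b) and Proposition~\ref{runs}, $M$ halts.
\end{proof}

\section{Nontiles and Vertex Figures}\label{conseq}

The known nontiles were certified by counting arguments. The first statement below shows that no effective family of such certificates can cover all nontiles.

\begin{corollary}
\begin{enumerate}[label=(\alph*)]
\item For each $d\ge3$, the set of $d$-dimensional nontiles is not recursively enumerable.
\item There is no computable function $h$ such that every $3$-dimensional combinatorial prototile with $n$ vertices admits a locally finite face-to-face tiling in which some vertex lies in at most $h(n)$ tiles.
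\end{enumerate}
\end{corollary}

\begin{proof}
The set of machines that do not halt is not recursively enumerable, so Theorem~\ref{main} gives (a).

For (b), suppose that $h$ exists. Given $M$, compute $P$ and its number $n$ of vertices. Search the finitely many coloured maps with at most $h(n)$ regions for one whose types are all vertex types of $P$. If $M$ halts, the figure of a suitable vertex is such a map. If $M$ does not halt, there is none, by Proposition~\ref{runs}. This would decide the halting problem.
\end{proof}

\begin{remark}
If $M$ does not halt, copies of $P$ cannot surround even one vertex. In that case $P$ is also a nonfacet in the sense of \cite{PS}: no $4$-polytope has all its facets isomorphic to $P$. When $M$ halts, our construction needs infinitely many tiles, with no bound on their diameters. It therefore does not settle whether being a nonfacet is decidable, nor the corresponding question for tilings with uniformly bounded tiles.
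\end{remark}

\end{document}
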